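\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newenvironment{proof}[1]{\par\smallskip\noindent{\sc Proof of #1.}\ }{\hfill$\Box$\par\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\Var}{{\rm Var}}
\newcommand{\Cov}{{\rm Cov}}
\newcommand{\E}{{\rm E}}
\newcommand{\PP}{{\rm P}}
\newcommand{\Q}{{\rm Q}}

\begin{document}
\title{On limit theorems for sums of shifted additive functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For sums of any number of additive functions evaluated at distinct linear forms we find necessary and sufficient conditions for the weak law of large numbers, for the existence of a limit distribution and, under slowly growing norming, for asymptotic normality. This carries the Erd\H{o}s--Wintner theorems of Hildebrand and Elliott beyond two summands and proves a conjecture of K\'atai.
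\end{abstract}

\section{Introduction and results}

Let $f_1,\ldots,f_k$ be real additive functions, i.e. $f_j(mn)=f_j(m)+f_j(n)$ for coprime $m,n$. Fix linear forms $L_j(n)=a_jn+b_j$ with integers $a_j\geq1$, $b_j\geq0$, no two of them proportional, and put
\[ F(n)=f_1(L_1(n))+\cdots+f_k(L_k(n)). \]
We regard $F$ as a random variable under the uniform distribution $\PP_x$ on the positive integers $n\leq x$. The letter $p$ stands for a prime.

For $k=1$ the classical criteria for sums of independent variables have well-known arithmetic counterparts (see e.g. \cite{EW39}, \cite{Ku64}, \cite{El79}, \cite{Ru79}). For $k\geq2$ sufficient conditions have long been available (Cf. \cite{Le49}, \cite{Ku64}, \cite{Ka69}). Necessity is harder, because one must exclude cancellation between the values of the $f_j$ at large primes, about which nothing is assumed. The Erd\H{o}s--Wintner theorem was extended to $f(n+1)-f(n)$ by Hildebrand \cite{Hi88} and to $k=2$ by Elliott \cite{El94} (see also \cite{Ti95}). As far as we know, the problem has remained open for every $k\geq3$, where the characteristic function of $F$ is a higher order correlation of multiplicative functions.

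In this note we solve it for all $k$. The plan is borrowed from Szewczak's converse theorems for continued fractions \cite{Sz09}. An inequality of L\'evy's type, for which a rough comparison of $\PP(A\cap B)$ with $\PP(A)\PP(B)$ suffices, passes from the sum to its largest term. A converse Kolmogorov argument then bounds the truncated variance. We observe that in our setting both steps involve only two summands at a time. Thus the binary correlation estimates of Tao \cite{Ta16} and Ter\"av\"ainen \cite{Te18} are enough, whatever $k$ is.

The first result is a Kolmogorov--Feller law, which for $k=1$ is due to Ruzsa \cite{Ru79}. Write
\[ U(f,x)=\min_{\lambda\in{\mathbb R}}\sum_{p\leq x}\frac{\min\{1,(f(p)-\lambda\log p)^2\}}{p}. \]

\begin{theorem}\label{t1}
Let $x\to\infty$ along any sequence and let $\beta=\beta(x)\to\infty$. Constants $\alpha=\alpha(x)$ with $\beta^{-1}(F-\alpha)\to0$ in $\PP_x$-probability exist if and only if
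\begin{equation}\label{eU}
U(f_j/\beta,x)\to0,\qquad j=1,\ldots,k.
\end{equation}
\end{theorem}

Since the norming is arbitrary, Theorem \ref{t1} also decides when $F$ is tight. This leads to the Erd\H{o}s--Wintner theorem for $k$ summands.

\begin{theorem}\label{t2}
The following conditions are equivalent:
\begin{itemize}
\item[(i)] for some $\alpha(x)$ the laws of $F-\alpha(x)$ are tight along some sequence $x\to\infty$;
\item[(ii)] for some $\alpha(x)$ the laws of $F-\alpha(x)$ converge as $x\to\infty$;
\item[(iii)] there are constants $\lambda_j$ such that the functions $g_j=f_j-\lambda_j\log$ satisfy
\[ \sum_p p^{-1}\min\{1,g_j(p)^2\}<\infty,\qquad j=1,\ldots,k. \]
\end{itemize}
The function $F$ itself has a limit distribution if and only if (iii) holds, $\sum_j\lambda_j=0$ and the series
$\sum_p p^{-1}\sum_j g_j(p)I_{[|g_j(p)|\leq1]}$ converges.
\end{theorem}

An additive function is said to have finite support if it vanishes on the powers of all but finitely many primes.

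\begin{corollary}\label{c1}
(a) If $F(n)\to0$ along a set of density one, then $f_j=\lambda_j\log+g_j$, where $\sum_j\lambda_j=0$, every $g_j$ has finite support, and $\sum_jg_j(L_j(n))=-\sum_j\lambda_j\log a_j$ for all $n\geq1$.

(b) If $F$ is bounded on a set of density one, then $f_j=\lambda_j\log+g_j$, where $\sum_j\lambda_j=0$ and $g_j$ is bounded on the integers coprime to $a_j$.
\end{corollary}

For consecutive shifts and $F(n)\to0$, part (a) was conjectured by K\'atai (Cf. \cite{Ka00}). For $F(n)=f(n+1)-f(n)$ the two parts go back to Erd\H{o}s \cite{Er46} and Wirsing \cite{Wi70}, and two summands are treated in \cite{El85}. The method also applies to one-sided hypotheses.

\begin{theorem}\label{t3}
Let $f$ be a real additive function, let $b_1,\ldots,b_k\geq0$ be distinct integers, and let $c_1,\ldots,c_k$ be non-zero reals with sum $0$. If $\sum_jc_jf(n+b_j)\geq0$ on a set of density one, then $f=\lambda\log+g$, where $g$ has finite support and $\sum_jc_jg(n+b_j)=0$ for all $n\geq1$.
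\end{theorem}

In the simplest case this says that an additive function with $f(n+1)\geq f(n)$ for almost all $n$ is a multiple of the logarithm. That case was conjectured in \cite{Er46} and proved under additional hypotheses by Mangerel \cite{Ma22}.

The last result is a converse to the Erd\H{o}s--Kac theorem. We assume the growth restriction on $\beta$ that is customary for $k=1$ (Cf. \cite{El79}, Ch. 16).

\begin{theorem}\label{t4}
Let $\beta(x)\nearrow\infty$ and $\beta(x^2)/\beta(x)\to1$. Then ${\cal L}(\beta^{-1}(F-\alpha))\to{\cal N}(0,1)$ for some $\alpha=\alpha(x)$ if and only if there are $\lambda_j=\lambda_j(x)$ such that the numbers
\begin{equation}\label{eg}
g_j(p)=f_j(p)/\beta-\lambda_j\log p
\end{equation}
satisfy, for every $\epsilon>0$,
\begin{equation}\label{eL}
\sum_{j}\sum_{p\leq x}\frac1p\,I_{[|g_j(p)|>\epsilon]}\to0,\qquad
\sum_{j}\sum_{p\leq x}\frac{g_j(p)^2}{p}\,I_{[|g_j(p)|\leq1]}\to1.
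\end{equation}
\end{theorem}

\section{Preliminaries}

Throughout, $x\to\infty$ along a sequence. The $f_j$ and $L_j$ are fixed, while other objects may depend on $x$. Unless stated otherwise, $C$ denotes constants depending only on the forms. Fix $p_0>k$ exceeding all prime factors of $\prod_ja_j\prod_{i<j}(a_ib_j-a_jb_i)$. For $p>p_0$ the conditions $p\mid L_j(n)$, $j\leq k$, define $k$ distinct residue classes. For every $d$ we have
\begin{equation}\label{ed}
\PP_x[\,d\mid L_j(n)]\leq C/d.
\end{equation}
Clearly
\begin{equation}\label{eB}
U(f/B,x)\leq U(f,x)\leq B^2U(f/B,x),\qquad B\geq1.
\end{equation}
Hence $U(f/B,x)$ is continuous in $B$. It decreases to $0$ as $B\to\infty$.

The first lemma removes the logarithms, the small primes and the prime powers.

\begin{lemma}\label{red}
Suppose that $\beta\to\infty$ and that the numbers (\ref{eg}) satisfy $\sum_{p\leq x}p^{-1}\min\{1,g_j(p)^2\}=O(1)$ for every $j$. Put
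\[ S(n)=\sum_j\ \sum_{p\mid L_j(n),\ p_0<p\leq x}g_j(p). \]
Then $\lambda_j\to0$, $g_j(p)\to0$ for every fixed $p$, and
$F/\beta-\sum_j\lambda_j\log x-S\to0$ in $\PP_x$-probability.
\end{lemma}
\begin{proof}{Lemma \ref{red}}
If $|\lambda_j|\geq c>0$ along a subsequence, then every fixed $p>e^{2/c}$ eventually has $|g_j(p)|>1$, contrary to the hypothesis. This gives the first two assertions.

Let $d$ be the product of those $p^m\,\|\,L_j(n)$ for which $p\leq p_0$ or $m\geq2$. By (\ref{ed}), $d$ is tight, and with probability $1-o(1)$ no prime factor of $L_j(n)$ exceeds $x$. On this event $f_j(L_j(n))/\beta-\lambda_j\log L_j(n)$ differs from the $j$-th term of $S$ by
\[ f_j(d)/\beta-\lambda_j\log d-\sum_{p\mid d,\ p>p_0}g_j(p), \]
which tends to $0$ for each fixed $d$. Finally, $\log L_j(n)-\log x$ is tight.
\end{proof}

We quote the Tur\'an--Kubilius inequality with its fourth power analogue (Elliott \cite{El80}), and Ruzsa's lower bound for the variance \cite{Ru83}.

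\begin{proposition}\label{TK}
Let $u(n)=\sum_{p\mid n}u(p)$ be real and $r\in\{2,4\}$. Then, with an absolute constant $C$,
\[ \E_x\Big|u-\sum_{p\leq x}\frac{u(p)}p\Big|^r\leq CD_r(u),\qquad
D_r(u)=\Big(\sum_{p\leq x}\frac{u(p)^2}p\Big)^{r/2}+\sum_{p\leq x}\frac{|u(p)|^r}p. \]
\end{proposition}

\begin{proposition}\label{Ru}
There are absolute constants $C,x_0$ such that for $x\geq x_0$ and every real additive $u$
\[ \min_\lambda\sum_{p\leq x}\frac{(u(p)-\lambda\log p)^2}{p}\leq C\,\Var_x[u]. \]
\end{proposition}

Let $\omega=\omega(x)\to\infty$, $\omega\leq\log\log x$. Denote by $\Q$ the probability measure on the integers $n\in(x/\omega,x]$ with weights proportional to $1/n$. For large $x$ we have $\Q\leq\omega\PP_x$. So a given convergence in $\PP_x$-probability remains valid under $\Q$ if $\omega$ grows slowly enough. Uniformly in $d$ and $r$,
\begin{equation}\label{eQ}
\Q[n\equiv r\ ({\rm mod}\ d)]=1/d+O(\omega/x).
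\end{equation}
For fixed $d,r$ and uniformly bounded $\phi$, a change of variable gives
\begin{equation}\label{edil}
\E_\Q[\phi(dn+r)]=d\,\E_\Q[\phi(n)I_{[n\equiv r\ ({\rm mod}\ d)]}]+o(1).
\end{equation}

The next statement is Theorem 1.4 in \cite{Te18}, written for sequences. It rests on \cite{MR16} and \cite{Ta16}.

\begin{proposition}\label{Te}
Let $G_1,G_2:{\mathbb N}\to[-1,1]$ be multiplicative functions, which may depend on $x$, and write $m(G)=x^{-1}\sum_{x\leq n\leq2x}G(n)$. Suppose that $m(G_1I_{[n\equiv a\ ({\rm mod}\ q)]})-m(G_1)/q\to0$ for all fixed $a,q$. Then for every fixed $h\neq0$
\[ \E_\Q[G_1(n)G_2(n+h)]-m(G_1)m(G_2)\to0. \]
\end{proposition}

Call $u$ {\em admissible} if $u(n)=\sum_{p\mid n}u(p)$, where the $u(p)$ are real, bounded uniformly in $p$ and $x$, and zero unless $p_0<p\leq x$. Put $\bar u=u-\sum_pu(p)/p$.

\begin{lemma}\label{mom}
For admissible $u$, every $j$ and $r\in\{2,4\}$,
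\[ \E_\Q[\bar u(L_j)]\to0,\qquad \Var_\Q[u(L_j)]=\Var_x[u]+o(1),\qquad
\E_\Q|\bar u(L_j)|^r\leq CD_r(u)+o(1). \]
\end{lemma}
\begin{proof}{Lemma \ref{mom}}
By (\ref{eQ}), both $\E_\Q[u(L_j)]$ and $\E_x[u]$ equal $\sum_pu(p)/p+O(\omega/\log x)$, and the main term is $O(\log\log x)$. There are $O(x\log\log x/\log x)$ products $pp'\leq Cx$, and larger products do not divide $L_j(n)$. Hence both second moments equal
\[ \sum_p\frac{u(p)^2}{p}+\sum_{p\neq p',\ pp'\leq x}\frac{u(p)u(p')}{pp'}+o(1). \]
This proves the first two relations.

For the third, $\Q$ is at most a constant times the average of the measures $\PP_y$ with $y=2^{-i}x\geq x/\omega$, $i\geq0$, and $L_j$ maps $[1,y]$ injectively into $[1,Cy]$. Apply Proposition \ref{TK} at $Cy$ and use $\sum_{x/\omega<p\leq x}1/p\to0$.
\end{proof}

To pass from shifts to general linear forms we use Tao's entropy decrement argument \cite{Ta16}, in the stationary form of \cite{FH18} and \cite{TT19}. We include the short proof.

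\begin{lemma}\label{ent}
Let $\xi$ be Haar distributed on $\prod_p{\mathbb Z}_p$, and let $X_i,Y_i$ be uniformly bounded real random variables such that $\{(\xi+i,X_i,Y_i)\}_{i\geq0}$ is strictly stationary. Fix integers $h,q\geq1$, and let ${\cal P}_m$ be the set of primes $p\equiv1\ ({\rm mod}\ q)$ in $(2^m,2^{m+1}]$. Then
\[ \liminf_m\frac1{|{\cal P}_m|}\Big|\sum_{p\in{\cal P}_m}\E\big[X_0Y_{ph}(pI_{[p\mid\xi]}-1)\big]\Big|=0. \]
\end{lemma}
\begin{proof}{Lemma \ref{ent}}
Since $\E|pI_{[p\mid\xi]}-1|\leq2$, we may round $X_i,Y_i$ and assume that they take finitely many values. Let $W_m=(X_i,Y_i)_{1\leq i\leq(2h+1)2^m}$. Let $\xi_m$ and $\zeta_m$ collect the residues of $\xi$ modulo the primes in $[2,2^m]$ and in $(2^m,2^{m+1}]$, respectively.

Write $H$ for entropy and $J_m$ for the mutual information of $W_m$ and $\zeta_m$. By stationarity and the independence of $\xi_m$ and $\zeta_m$,
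\[ H(W_{m+1}\,|\,\xi_{m+1})\leq2H(W_m\,|\,\xi_m,\zeta_m)\leq2\big(H(W_m\,|\,\xi_m)-J_m\big). \]
Thus $\sum_m2^{-m}J_m<\infty$. Since $|{\cal P}_m|\gg2^m/m$ for large $m$, we get $\liminf_mJ_m/|{\cal P}_m|=0$.

The sum to be estimated equals $\E[G]$, where
\[ G=\sum_{p\in{\cal P}_m}2^{-m}\sum_{i=1}^{2^m}X_iY_{i+ph}\,(pI_{[p\mid\xi+i]}-1) \]
is a function of $(W_m,\zeta_m)$. Under the product of the laws of $W_m$ and $\zeta_m$, and given $W_m$, the terms indexed by $p$ are independent, centered and uniformly bounded. Hoeffding's lemma and the variational inequality for relative entropy give
\[ s\E[G]\leq J_m+C's^2|{\cal P}_m|,\qquad s\in{\mathbb R}, \]
with $C'$ independent of $m$. Therefore $|\E[G]|\leq2(C'J_m|{\cal P}_m|)^{1/2}$.
\end{proof}

The following lemma replaces the mixing assumption of \cite{Sz09}.

\begin{lemma}\label{cov}
Let $u,v$ be admissible, $\sum_p(u(p)^2+v(p)^2)/p=O(1)$, and $u(p)\to0$ for every fixed $p$. Then $\Cov_\Q[u(L_i),v(L_j)]\to0$ for $i\neq j$.
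\end{lemma}
\begin{proof}{Lemma \ref{cov}}
Fix $\epsilon\in(0,1/4)$. Write $u=u_1+u_2+u_3$ according as $p\leq x^\epsilon$, $x^\epsilon<p\leq x^{1-2\epsilon}$ or $p>x^{1-2\epsilon}$, and split $v$ in the same way. By Lemma \ref{mom} all six parts have bounded variances, and those of $u_3,v_3$ are $O(\epsilon)+o(1)$. So the terms involving $u_3$ or $v_3$ contribute $O(\sqrt\epsilon)+o(1)$.

By (\ref{eQ}), the covariance of $I_{[p\mid L_i]}$ and $I_{[p'\mid L_j]}$ is $O(\omega/x)$ if $p\neq p'$, and $-p^{-2}+O(\omega/x)$ if $p=p'$. The pairs $(u_1,v_1)$, $(u_1,v_2)$, $(u_2,v_1)$ involve only $pp'\leq x^{1-\epsilon}$, so they contribute $O(\sum_p|u(p)|p^{-2})+o(1)=o(1)$.

It therefore suffices to treat $u,v$ supported on primes $p>x^\epsilon$. By linearity we may assume $0\leq u(p),v(p)\leq1$. Then $\bar u,\bar v$ are uniformly bounded on $[1,x^2]$.

For $s\in[0,1]$ the function $G_s(n)=\prod_{p\mid n}(1-sv(p))$ is multiplicative with values in $[0,1]$. We have $G_s(n)=\sum_{d\mid n}b(d)$, where $|b|\leq1$ and $b$ is supported on integers without prime factors up to $x^\epsilon$. There are $o(x)$ such integers up to $2x$, so $G_s$ satisfies the hypothesis of Proposition \ref{Te}.

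For $n\leq x^2$, $G_s(n)$ is a polynomial in $s$ of degree at most $2/\epsilon$, with linear coefficient $-v(n)$. By interpolation, $v$ is a fixed linear combination of finitely many $G_s$. Since $m(v)=\sum_pv(p)/p+o(1)$, Proposition \ref{Te} yields
\begin{equation}\label{eorth}
\E_\Q[\bar v(n)\bar v(n+l)]\to0,\qquad l\geq1.
\end{equation}

Put $q=a_ia_j$, $r=a_jb_i$ and $h=a_ib_j-a_jb_i$. The assumptions on $u$ and $v$ are now symmetric, so we may suppose $h>0$. Pass to a subsequence along which $\E_\Q[\bar u(L_i)\bar v(L_j)]$ tends to a limit $c$, and along which the $\Q$-law of
\[ \big(n,\ (\bar u(n+l),\bar v(n+l))_{l\geq0}\big) \]
converges to that of some $(\xi,(X'_l,Y_l)_{l\geq0})$. Here $n$ is viewed as an element of $\prod_p{\mathbb Z}_p$. Set $X_l=qX'_lI_{[\xi+l\equiv r\ ({\rm mod}\ q)]}$. The assumptions of Lemma \ref{ent} hold, and by (\ref{eorth}) the $Y_l$ are orthogonal.

Let $p\equiv1\ ({\rm mod}\ q)$ be a fixed prime. For large $x$ the functions $u,v$ are unchanged when the argument is multiplied by a fixed integer. Hence
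\[ \bar u(L_i(n))\,\bar v(L_j(n))=\bar u(pqn+pr)\,\bar v(pqn+pr+ph), \]
and (\ref{edil}) gives $c=\E[X_0Y_{ph}\,pI_{[p\mid\xi]}]$. Averaging over $p\in{\cal P}_m$ and using Lemma \ref{ent}, we obtain
\[ |c|\leq\limsup_m\Big|\E\Big[X_0\,\frac1{|{\cal P}_m|}\sum_{p\in{\cal P}_m}Y_{ph}\Big]\Big|=0, \]
the last step by orthogonality.
\end{proof}

We can now prove our substitute for L\'evy's inequality. Consider pairs $(j,p)$ with $j\leq k$ and $p_0<p\leq x$, and say that $(j,p)$ {\em occurs} if $p\mid L_j(n)$. For a set ${\cal A}$ of pairs put $\tau({\cal A})=\sum_{(j,p)\in{\cal A}}1/p$.

\begin{lemma}\label{levy}
Let ${\cal B}\subset{\cal A}$ and $\tau({\cal A})\leq1/4$. Suppose that every fixed pair lies outside ${\cal A}$ for large $x$. Then
\[ \Q[\,\mbox{exactly one pair of ${\cal A}$ occurs, and it belongs to ${\cal B}$}\,]\geq\tfrac34\tau({\cal B})-o(1). \]
\end{lemma}
\begin{proof}{Lemma \ref{levy}}
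Let $T_{\cal A}$ and $T_{\cal B}$ count the occurring pairs of ${\cal A}$ and ${\cal B}$. The indicator of the event is at least $T_{\cal B}-T_{\cal B}(T_{\cal A}-1)$, and $\E_\Q[T_{\cal B}]=\tau({\cal B})+o(1)$.

The product $T_{\cal B}(T_{\cal A}-1)$ counts the couples of distinct occurring pairs, the first from ${\cal B}$ and the second from ${\cal A}$. For couples belonging to the same form use (\ref{eQ}) with $d=pp'\leq Cx$. For couples belonging to different forms use Lemma \ref{cov}. This gives
$\E_\Q[T_{\cal B}(T_{\cal A}-1)]\leq\tau({\cal B})\tau({\cal A})+o(1)$.
\end{proof}

Finally we recall the Kubilius model (Cf. \cite{Ku64}; \cite{El79}, Ch. 3).

\begin{proposition}\label{Ku}
Let $\xi$ be Haar distributed on $\prod_p{\mathbb Z}_p$, and let $\log y/\log x\to0$. Then the total variation distance between the $\PP_x$-law of $(I_{[p\mid L_j(n)]})_{j\leq k,\ p_0<p\leq y}$ and the law of $(I_{[p\mid L_j(\xi)]})_{j\leq k,\ p_0<p\leq y}$ tends to $0$.
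\end{proposition}

Indeed, the fundamental lemma of the sieve (\cite{HR74}, Theorem 2.5) shows that the two probabilities of a pattern are asymptotically equal, uniformly over patterns whose occurring primes have product $d\leq\sqrt x$. In the model $\E[\log d]\leq C\log y$, so these patterns carry probability $1-o(1)$.

\section{Proofs}

\begin{proof}{Theorem \ref{t1}}
Let $\lambda_j$ attain the minimum in $U(f_j/\beta,x)$, and define $g_j$ by (\ref{eg}) and $S$ as in Lemma \ref{red}. For $K\geq1$ let $u_j^K$ be the admissible function with $u_j^K(p)=g_j(p)I_{[|g_j(p)|\leq K]}$ for $p_0<p\leq x$. Put
\[ S_K=\sum_j\bar u_j^K(L_j),\qquad {\cal A}_K=\{(j,p):|g_j(p)|>K\},\qquad\tau_K=\tau({\cal A}_K). \]
Let $E_K$ be the event that no pair of ${\cal A}_K$ occurs. On $E_K$ the difference $S-S_K$ is constant.

Assume (\ref{eU}). Then $\PP_x(E_1)\to1$ by (\ref{ed}), and $\E_x[S_1^2]\to0$ by Proposition \ref{TK}. Lemma \ref{red} now gives the weak law.

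Conversely, assume that the weak law holds and (\ref{eU}) fails. Along a subsequence $\sum_jU(f_j/\beta,x)\geq\eta$ for some $\eta\in(0,1/4]$. Enlarging $\beta$ preserves the weak law, so by (\ref{eB}) we may assume that
\begin{equation}\label{eeta}
\sum_jU(f_j/\beta,x)=\eta.
\end{equation}
The notation above now refers to this $\beta$. By Lemma \ref{red} there are constants $\gamma=\gamma(x)$ with $S-\gamma\to0$ in $\PP_x$-probability. Choose $\omega$ so that the same is true under $\Q$. From now on probabilities and norms refer to $\Q$, and $K$ is fixed while $x\to\infty$.

Put $\gamma_K=\gamma-\sum_j\sum_pu_j^K(p)/p$. Then $S-\gamma=S_K-\gamma_K$ on $E_K$, and
\[ \Q(E_K)\geq1-\tau_K-o(1)\geq3/4-o(1). \]
By Markov's inequality it follows that
\begin{equation}\label{egam}
|\gamma_K|\leq2\|S_K\|_4+o(1).
\end{equation}
In particular $\|S_1-\gamma_1\|_4\leq C+o(1)$, by (\ref{eeta}) and Lemma \ref{mom}.

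We first bound the large terms. Let $K\geq2$. Suppose that exactly one pair $(j,p)$ of ${\cal A}_1$ occurs and that it belongs to ${\cal A}_K$. Then
\[ S-\gamma=S_1-\gamma_1+g_j(p), \]
so either $|S-\gamma|>1$ or $|S_1-\gamma_1|>K/2$. Lemma \ref{levy} and Markov's inequality give
\begin{equation}\label{etail}
\tau_K\leq CK^{-4}+o(1).
\end{equation}
Summing over dyadic ranges of $|g_j(p)|$, we find
\[ \sum_p\frac{u_j^K(p)^2}p\leq C+o(1),\qquad\sum_p\frac{u_j^K(p)^4}p\leq C\log K+o(1). \]
Hence by Lemma \ref{mom}
\begin{equation}\label{efour}
\|S_K\|_4^4\leq C\log K+o(1).
\end{equation}

Next we bound the truncated variance. The variables $(S_K-\gamma_K)I_{E_K}$ tend to $0$ in probability and are bounded in $L^4$, so they tend to $0$ in $L^2$. On the complement of $E_K$ we use the Cauchy--Schwarz inequality and (\ref{egam})--(\ref{efour}). This gives
\[ \Var_\Q[S_K]\leq\|S_K-\gamma_K\|_4^2\,\tau_K^{1/2}+o(1)\leq CK^{-2}\sqrt{\log K}+o(1). \]
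On the other hand, Lemmas \ref{cov} and \ref{mom} show that
\[ \Var_\Q[S_K]=\sum_j\Var_x[u_j^K]+o(1). \]
Since $g_j(p)\to0$ for $p\leq p_0$, Proposition \ref{Ru} yields
\begin{equation}\label{efin}
\begin{aligned}
\sum_jU(f_j/\beta,x)&\leq\tau_K+2\sum_j\min_\lambda\sum_{p\leq x}\frac{(u_j^K(p)-\lambda\log p)^2}{p}+o(1)\\
&\leq\tau_K+C\,\Var_\Q[S_K]+o(1).
\end{aligned}
\end{equation}
Thus $\eta\leq CK^{-2}\sqrt{\log K}$ for every $K\geq2$, which is impossible.
\end{proof}

\begin{proof}{Theorem \ref{t2}}
Assume (i) and fix $j$. Suppose that $U(f_j,x)\to\infty$ along a subsequence of the given sequence. By (\ref{eB}) we can then choose $\beta\to\infty$ with $U(f_j/\beta,x)=1$. Tightness implies the weak law with this $\beta$, contrary to Theorem \ref{t1}. So $U(f_j,x)$ is bounded along the sequence.

The minimizing values of $\lambda$ are then bounded as well, for otherwise each fixed prime would eventually contribute $1/p$ along a subsequence. By Fatou's lemma any limit point $\lambda_j$ of these values satisfies (iii).

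Assume (iii). Let $\xi$ be Haar distributed on $\prod_p{\mathbb Z}_p$, write $v_p$ for the $p$-adic valuation, and put
\[ \xi_p=\sum_jg_j\big(p^{v_p(L_j(\xi))}\big),\qquad
\mu_p=\frac1p\sum_jg_j(p)I_{[|g_j(p)|\leq1]},\qquad M(x)=\sum_{p\leq x}\mu_p. \]
The $\xi_p$ are independent, and by the three series theorem $Z=\sum_p(\xi_p-\mu_p)$ converges almost surely.

For fixed $y$, the contribution of the primes $p\leq y$ to $\sum_jg_j(L_j(n))$ converges in law to $\sum_{p\leq y}\xi_p$. This holds jointly with the convergence of $n/x$ to an independent variable $\theta$, uniform on $(0,1)$. By (\ref{ed}) and Proposition \ref{TK}, the contribution of the other primes, less $M(x)-M(y)$, tends to $0$ in probability as $x\to\infty$ and then $y\to\infty$. With $\Lambda=\sum_j\lambda_j$ we obtain
\begin{equation}\label{elim}
{\cal L}\big(F-M(x)-\Lambda\log x\big)\to{\cal L}\Big(Z+\Lambda\log\theta+\sum_j\lambda_j\log a_j\Big).
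\end{equation}
This is (ii), which trivially implies (i).

By (\ref{elim}), $F$ has a limit distribution exactly when (iii) holds and $M(x)+\Lambda\log x$ converges. Since $M(x)=O(\log\log x)$, the last assertion follows.
\end{proof}

\begin{proof}{Corollary \ref{c1}}
In both cases $F$ is tight, so (\ref{elim}) holds and $M(x)+\Lambda\log x$ is bounded. Hence $\Lambda=0$. The variable $Z$ is constant in case (a) and bounded in case (b). Writing ${\rm osc}$ for the essential oscillation, we have by independence
\[ \sum_p{\rm osc}\,\xi_p\leq{\rm osc}\,Z. \]
For $p>p_0$ the variable $\xi_p$ takes each of the values $0$ and $g_j(p^m)$ with positive probability. Therefore $\sup_m|g_j(p^m)|\leq{\rm osc}\,\xi_p$.

In case (a) every $\xi_p$ is almost surely constant, so the $g_j$ have finite support. As a function on ${\mathbb Z}_p$, $\xi_p$ is locally constant at every positive integer. Thus $\sum_jg_j(L_j(n))$ does not depend on $n$, and $F(n)\to0$ identifies its value.

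In case (b) it remains to consider the primes $p\leq p_0$ not dividing $a_j$. Near the zero of $L_j$ in ${\mathbb Z}_p$, all terms of $\xi_p$ except the $j$-th are constant. So $g_j(p^m)$ is bounded in $m$.
\end{proof}

\begin{proof}{Theorem \ref{t3}}
Take $f_j=c_jf$ and $L_j(n)=n+b_j$. Constants may now depend on the $c_j$.

We first show that $U(f,x)$ is bounded. If not, then along a sequence there is $\beta\to\infty$ with $U(f/\beta,x)=1/(4k)$. Let $g=f/\beta-\lambda\log$ with the minimizing $\lambda$. We follow the proof of Theorem \ref{t1} with $g_j=c_jg$, but truncate all $g_j$ by the same condition $|g(p)|\leq K$. Since $\sum_jc_j=0$, the centering constants cancel. Hence $S=S_K$ on $E_K$, and by Lemma \ref{red} the negative part $S^-$ tends to $0$ in probability. For suitable $\omega$ this also holds under $\Q$.

Apply Lemma \ref{levy} to ${\cal A}_1$ and ${\cal B}=\{(j,p)\in{\cal A}_K:c_jg(p)<0\}$. The $c_j$ have both signs, so $\tau({\cal B})\geq\tau_K/k$. On the event of that lemma, $S_1\geq K\min_j|c_j|-S^-$. This gives (\ref{etail}), and then (\ref{efour}). Since $\E_\Q[S_K]\to0$, we have
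\[ \|S_K\|_1=2\|S_K^-\|_1+o(1)\leq2\|S_K\|_4\,\tau_K^{3/4}+o(1). \]
By H\"older's inequality,
\[ \|S_K\|_2\leq\|S_K\|_1^{1/3}\|S_K\|_4^{2/3}\leq CK^{-1}(\log K)^{1/4}+o(1). \]
As in (\ref{efin}), this contradicts $U(f/\beta,x)=1/(4k)$ when $K$ is large.

So $U(f,x)$ is bounded. As in the proof of Theorem \ref{t2}, $f=\lambda\log+g$ with $\sum_pp^{-1}\min\{1,g(p)^2\}<\infty$. That proof, with the truncation $|g(p)|\leq1$, has $\mu_p=0$ and $\Lambda=0$. It shows that $F$ converges in law to $\sum_p\xi_p$, which is therefore non-negative. By independence
\[ \liminf_{y\to\infty}\sum_{p\leq y}{\rm ess\,inf}\,\xi_p\geq0, \]
and every $\xi_p$ is bounded below.

Near the point $-b_j\in{\mathbb Z}_p$ the variable $\xi_p$ equals $c_jg(p^m)$ plus a constant, where $m=v_p(\xi+b_j)$. As the $c_j$ have both signs, $g(p^m)$ is bounded in $m$. Thus $\E[\xi_p]=0$ and ${\rm ess\,inf}\,\xi_p\leq0$. It follows that every $\xi_p$ vanishes almost surely, and we conclude as in Corollary \ref{c1}(a).
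\end{proof}

\begin{proof}{Theorem \ref{t4}}
Given the numbers (\ref{eg}), put
\[ m(y,z)=\sum_j\sum_{y<p\leq z}\frac{\min\{1,g_j(p)^2\}}p,\qquad
Z(y)=\sum_{p_0<p\leq y}\ \sum_jg_j(p)I_{[p\mid L_j(\xi)]}, \]
with $\xi$ as in Proposition \ref{Ku}. We call a sequence of random variables {\em normal} if, after suitable shifts, it converges in law to ${\cal N}(0,1)$. Two observations will be used.

First, let $m(1,x)=O(1)$. Then $g_j(p)\to0$ for every fixed $p$ by Lemma \ref{red}. So the independent terms of $Z(x)$, indexed by $p$, are infinitesimal, and the squares of their truncated means have sum $o(1)$. By the classical normal convergence criterion (Cf. \cite{GK54}, \S26), $Z(x)$ is normal if and only if (\ref{eL}) holds.

Second, let $z\to\infty$, $\log y/\log z\to0$, $m(1,z)=O(1)$ and $m(y,z)\to0$. By (\ref{ed}) and Proposition \ref{TK}, under $\PP_z$ the primes in $(y,z]$ contribute only a constant and a term tending to $0$ in probability. By Lemma \ref{red} and Proposition \ref{Ku}, $F/\beta$ is normal under $\PP_z$ if and only if $Z(y)$ is normal.

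Assume (\ref{eL}). Then $m(1,x)=O(1)$, and $m(x^{1/R},x)\to0$ for every fixed $R$, hence for some $R\to\infty$. Take $y=x^{1/R}$ and $z=x$. After a shift, $Z(x)-Z(y)$ tends to $0$ in probability. The two observations show that $F/\beta$ is normal.

Conversely, assume that $F/\beta$ is normal. Choose $M\to\infty$ so slowly that $x^{1/M}\to\infty$ and $\beta(x^{M})/\beta(x^{1/M})\to1$. Then $F/\beta(x)$ is normal under $\PP_z$ for any choice of $z\in[x^{1/M},x^M]$. Theorem \ref{t1} and (\ref{eB}) show, as in the proof of Theorem \ref{t2}, that $U(f_j/\beta(x),x^M)=O(1)$. Let $\lambda_j$ attain this minimum, so that $m(1,x^M)=O(1)$.

Put $R=\exp\sqrt{\log M}$. Each of $[x^{1/M},x]$ and $[x,x^M]$ contains $\lfloor\sqrt{\log M}\rfloor$ disjoint intervals of the form $(y,y^R]$. Hence there are $y_1\leq x\leq y_2$, with $(y_i,y_i^R]\subset[x^{1/M},x^M]$, such that
\[ m(y_i,y_i^R)\to0,\qquad i=1,2. \]
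By the second observation both $Z(y_1)$ and $Z(y_2)$ are normal.

Independence now forces $|\E e^{it(Z(y_2)-Z(y_1))}|\to1$ for every $t$, and a fortiori $|\E e^{it(Z(x)-Z(y_1))}|\to1$. Thus, after a shift, $Z(x)-Z(y_1)$ tends to $0$ in probability. So $Z(x)$ is normal, and the first observation gives (\ref{eL}).
\end{proof}

\end{document}
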